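\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\overline{\sigma}}

\begin{document}

\title{\bf Large-Scale Lipschitz Estimates for \\ Minimal Surfaces in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove large-scale Lipschitz estimates for hypersurfaces in $\R^d$ that minimize a random area functional. The medium is stationary and isotropic in law, has a finite range of dependence, and may have arbitrary finite contrast. A minimizer that is flat at one scale stays flat, with almost the same normal, down to a random microscopic scale. For $d\le 7$ initial flatness is not needed, and every entire minimizer has an asymptotic normal. In all dimensions, minimizers with planar boundary data are Lipschitz graphs in the interior, up to an error that is a power of the logarithm of the system size. We also obtain an algebraic convergence rate for the surface tension in every direction, without assuming isotropy. These results extend to hypersurfaces the theorems on convergence rates and straightness of geodesics in first-passage percolation.
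\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this paper is to develop a regularity theory at large scales for hypersurfaces that minimize area in a random medium. Let $d\ge 2$. For a set $E\subset\R^d$ of locally finite perimeter and a Borel set $U$, we consider
\begin{equation}\label{area}
\A(E,U)=\int_{U\cap\partial^*E}a\big(x,\nu_E(x)\big)\,d\Hd(x),
\end{equation}
where $\partial^*E$ is the reduced boundary and $\nu_E$ the outer normal. The integrand $a$ is random. We always assume that it is continuous, that $a(x,\cdot)$ is a norm for each $x$, and that
\begin{equation}\label{bounds}
|\xi|\le a(x,\xi)\le\Lambda|\xi|\qquad\text{for all }x,\xi\in\R^d,
\end{equation}
where $\Lambda\ge1$ is fixed. We also assume stationarity and a unit range of dependence:
\begin{gather}
a(\cdot+z,\cdot)\text{ has the same law as $a$, for every }z\in\R^d,\label{stat}\\
a|_{U\times\R^d}\text{ and }a|_{V\times\R^d}\text{ are independent if }\operatorname{dist}(U,V)\ge1.\label{dep}
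\end{gather}
For the regularity estimates we need, in addition, isotropy in law:
\begin{equation}\label{iso}
(x,\xi)\mapsto a(Ox,O\xi)\text{ has the same law as $a$, for every }O\in SO(d).
\end{equation}
An example is $a(x,\xi)=\Psi\big(\sum_{y\in\Pi}\chi(|x-y|)\big)|\xi|$, where $\Pi$ is a homogeneous Poisson process, $\chi$ is continuous and supported in $[0,1/2)$, and $\Psi:\R\to[1,\Lambda]$ is continuous. The area of a hypersurface in a random Riemannian metric $g$ is also of the form \eqref{area}, with $a=(\det g)^{1/2}(g^{-1}\xi\cdot\xi)^{1/2}$.

We call $E$ a \emph{minimizer} in an open set $D$ if $\A(E,U)\le\A(F,U)$ whenever $U$ is open and $E\triangle F\Subset U\Subset D$. We write $\partial E$ for the set of points $x$ such that $0<|E\cap B(x,r)|<|B(x,r)|$ for all $r>0$.

For a unit vector $\nu$, the \emph{flatness} $h(E,x,r,\nu)$ is the least $\delta\ge0$ such that, up to null sets,
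\begin{equation}\label{flat}
\{y:(y-x)\cdot\nu<-\delta r\}\subset E\subset\{y:(y-x)\cdot\nu\le\delta r\}\qquad\text{in }B(x,r).
\end{equation}
We set $h(E,x,r)=\min_{|\nu|=1}h(E,x,r,\nu)$. Note that $h\le1$.

Our two main results are as follows.

\begin{theorem}\label{main-1}
Suppose that $a$ satisfies \eqref{bounds}--\eqref{iso}, and let $0<s<d-1$. There exist positive constants $\alpha,\gamma,\varepsilon_0,C$, depending only on $d$, $\Lambda$ and $s$, and a random function $\X:\R^d\to[1,\infty]$, constant on each cube $z+[0,1)^d$ with $z\in\Z^d$, such that
\begin{equation}\label{tail}
\PP\big(\X(x)>t\big)\le C\exp(-t^s)\qquad\text{for all }x\in\R^d,\ t\ge1,
\end{equation}
and the following holds. Let $E$ be a minimizer in $B(x,R)$ with $x\in\partial E$ and $h(E,x,R,\nu)\le\varepsilon_0$. Then, for $\X(x)\le r\le R$,
\begin{equation}\label{Lip}
h(E,x,r,\nu)\le C\big\{h(E,x,R,\nu)+r^{-\alpha}\big\},
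\end{equation}
and
\begin{equation}\label{decay}
h(E,x,r)\le C\big\{(r/R)^\gamma\, h(E,x,R,\nu)+r^{-\alpha}\big\}.
\end{equation}
\end{theorem}

\begin{theorem}\label{main-2}
Let $2\le d\le7$, and let $a$ and $s$ be as in Theorem \ref{main-1}. Then $\X$ and $C$ can be chosen so that every minimizer $E$ in $B(x,R)$ with $x\in\partial E$ satisfies
\begin{equation}\label{decay-7}
h(E,x,r)\le C\big\{(r/R)^\gamma+r^{-\alpha}\big\}\qquad\text{for }\X(x)\le r\le R.
\end{equation}
Moreover, almost surely, for every minimizer $E$ in $\R^d$ with $\partial E\neq\emptyset$ there is a unit vector $\nu$ such that
\begin{equation}\label{Bernstein}
h(E,x,r,\nu)\le Cr^{-\alpha}\qquad\text{for all }x\in\partial E\text{ and }r\ge\X(x).
\end{equation}
\end{theorem}

In \eqref{Lip} the vector $\nu$ is the same at all scales, so this is a Lipschitz estimate for $\partial E$ above the scale $\X$. Theorem \ref{main-1} is a random counterpart of De Giorgi's regularity theorem, and Theorem \ref{main-2} of the Bernstein-type theorem that follows from the work of Simons \cite{Simons}.

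For $d=2$, minimizers are bounded by geodesics of a first-passage percolation model, and the quantitative theory of geodesics is well developed. Alexander \cite{Alexander} proved an algebraic rate of convergence to the time constant. Newman and Piza \cite{NP} bounded the wandering of geodesics by a sublinear power in directions of curvature. Newman \cite{Newman} showed, under a curvature hypothesis on the limit shape, that infinite geodesics have asymptotic directions. Howard and Newman \cite{HN} obtained such straightness results unconditionally in a rotation-invariant model. These arguments cut a path into consecutive pieces, and they do not apply to hypersurfaces in dimension $d\ge3$.

Random minimal hypersurfaces were introduced on the lattice by Kesten \cite{Kesten}. Laws of large numbers and large deviation estimates for their area were obtained in \cite{Kesten,RT,Zhang}, and qualitative homogenization in the continuum in \cite{CDSZ}. The fluctuations of the minimal area about its mean were estimated in \cite{BR,DG}. For the shape of the surface, there is a localization theorem on the lattice for weak disorder and $d\ge4$ \cite{BGP}. There are also estimates of roughness exponents in a model where the surface is a graph by definition and area is replaced by the Dirichlet energy \cite{DEHP}. To our knowledge, for $d\ge3$ and general contrast it was open whether flatness persists across scales, whether entire minimizers have a direction, and whether the minimal area converges at an algebraic rate in a general direction.

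In periodic media, plane-like minimizers exist in every direction \cite{CL}, but the homogenized surface tension may fail to be differentiable \cite{CGN}. The closest large-scale regularity theorem for an interface that we know is due to Feldman \cite{Feldman}, for the one-phase Bernoulli problem in periodic media.

The proof of Theorem \ref{main-1} follows the scheme introduced by Armstrong and Smart \cite{ASm} and formulated as a general tool for Lipschitz estimates by Armstrong and Shen \cite[Theorem 3.2]{ASh}. That scheme is a quantitative form of the method of Avellaneda and Lin \cite{AL}. At each scale one compares the solution with a solution of the homogenized problem, whose flatness improves. If the errors are summable over the scales, the slopes of the best affine approximations remain under control. Here half-spaces take the place of affine functions, and the homogenized problem is Plateau's problem. There are two obstacles.

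The first is to find a summable error estimate. The argument in \cite{ASm} uses uniform convexity, which the area lacks. We combine concentration of measure with a count of coarse-grained shapes, in the spirit of \cite{Kesten,Alexander,RT,Zhang}. In place of the reflection arguments used for surfaces in \cite{Kesten,Zhang}, we observe that the expected cost of staying close to a given profile is a \emph{convex} and translation-invariant functional of the profile. Mollifying the profile therefore lowers this cost, and a mollified profile is locally almost affine.

The second obstacle is that Plateau's problem is not stable. Nearly minimal area does not by itself place a surface within an algebraic distance of a minimal one. We therefore compare $E$ with the solution of a penalized problem, as in the selection principle of Cicalese and Leonardi \cite{CiLe}.

Our error estimates do not use isotropy. Let $P_\nu=\{x:x\cdot\nu<0\}$ and $B_L=B(0,L)$, and define
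\begin{equation}\label{tau}
\tau(L,\nu)=\min\big\{\A(E,\overline{B_L}):\ E=P_\nu\text{ outside }B_L\big\}.
\end{equation}
Let $\omega_{d-1}$ denote the volume of the unit ball of $\R^{d-1}$.

\begin{theorem}\label{main-rate}
Suppose that $a$ satisfies \eqref{bounds}--\eqref{dep}. There is a deterministic norm $\bs$ on $\R^d$ with the following property. Let $0<\beta<\frac{d-1}{4d+1}$ and $L\ge1$. With probability at least $1-C\exp(-L^{d-1-3d\beta})$,
\begin{equation}\label{rate}
\big|\tau(L,\nu)-\bs(\nu)\,\omega_{d-1}L^{d-1}\big|\le CL^{d-1-\beta}\qquad\text{for all unit vectors }\nu.
\end{equation}
On the same event, if $\nu$ minimizes $\bs$ on the unit sphere, then every minimizer $E$ of \eqref{tau} satisfies
\begin{equation}\label{wander}
h(E,0,L,\nu)\le CL^{-\beta/(2d)}.
\end{equation}
Here $C$ depends only on $d$, $\Lambda$ and $\beta$. Under \eqref{iso}, estimate \eqref{wander} holds for every $\nu$.
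\end{theorem}

Together, Theorems \ref{main-1} and \ref{main-rate} show that overhangs have at most polylogarithmic size, in every dimension.

\begin{theorem}\label{main-graph}
Let $a$, $s$ and $\alpha$ be as in Theorem \ref{main-1}. Let $N\ge1$, $L\ge2$ and $t=((N+d)\log L)^{1/s}$. With probability at least $1-CL^{-N}$, for every $\nu$ and every minimizer $E$ of \eqref{tau},
\begin{equation}\label{rough}
|(x-y)\cdot\nu|\le C\big(|x-y|+t\big)^{1-\alpha}\qquad\text{for all }x,y\in\partial E\cap B_{L/4}.
\end{equation}
On the same event, $\partial E\cap B_{L/4}$ lies within distance $t$ of the graph over $\nu^\perp$ of a function with Lipschitz constant at most $Ct^{-\alpha}$. The constant $C$ depends only on $d$, $\Lambda$, $s$ and $N$.
\end{theorem}

We do not expect the exponents $\alpha$ and $\beta$ to be optimal, and we make no claim about the existence of nontrivial entire minimizers. Isotropy is used only to know that $\bs$ is a multiple of the Euclidean norm. Without it, the curvature of $\bs$ is an open problem even for $d=2$.

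We close with some notation. We write $Q_r=(-r/2,r/2)^d$, $Q_r(x)=x+Q_r$, $p_\xi(x)=\xi\cdot x$, and $U^t=\{x:\operatorname{dist}(x,U)<t\}$. Integrals over hypersurfaces are taken with respect to $\Hd$. The constants $c$ and $C$ are deterministic and depend only on $d$, $\Lambda$, and the exponent $\beta$ or $s$ under consideration.

\section{Homogenization and rates for the surface tension}

In this section we assume \eqref{bounds}--\eqref{dep}. Isotropy is not used, except in the last assertion of Lemma \ref{lemma-sigma}.

\subsection{Minimizers and the homogenized surface tension}

For $u\in BV_{\rm loc}$ we set
$$
\A(u,U)=\int_Ua\Big(x,\frac{dDu}{d|Du|}\Big)\,d|Du|,
$$
so that $\A(E,U)=\A(\one_E,U)$. The expression $\int_U\bs(Du)$ is defined in the same way. The functional $\A(\cdot,U)$ is convex, and it is lower semicontinuous in $L^1_{\rm loc}$ if $U$ is open. It satisfies the coarea formula
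$$
\A(u,U)=\int_\R\A(\{u>t\},U)\,dt.
$$
In particular, truncating $u$ does not increase it. For these facts, and for traces of $BV$ functions, see \cite{AFP}.

Let $E$ be a minimizer in $D$ and let $v\in BV_{\rm loc}(D)$. Replace $\one_E$ by $v$ in a ball $B(x,\rho)\Subset D$, and use the level sets of the resulting function as competitors. For almost every $\rho$ this gives
\begin{equation}\label{paste}
\A(E,B(x,\rho))\le\A(v,B(x,\rho))+\Lambda\int_{\partial B(x,\rho)}|v-\one_E|.
\end{equation}
Taking $v=0$, we obtain
\begin{equation}\label{upper-density}
|D\one_E|(B(x,\rho))\le C\rho^{d-1}.
\end{equation}
With $m(\rho)=|E\cap B(x,\rho)|$, the same choice and the isoperimetric inequality give $m^{1-1/d}\le Cm'$. We integrate this inequality and argue likewise with $v=1$ to find
\begin{equation}\label{density}
\min\big\{|E\cap B(x,\rho)|,\ |B(x,\rho)\setminus E|\big\}\ge c\rho^d\qquad\text{if }x\in\partial E.
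\end{equation}

As in the periodic case \cite{CT}, we define the surface tension by a cell problem with affine data. For an open cube $Q$, let
$$
\mu(Q,\xi)=\min\big\{\A(u,\overline Q):\ u\in BV_{\rm loc}(\R^d),\ u=p_\xi\text{ outside }Q\big\},
$$
and set $\sigma_r(\xi)=r^{-d}\,\EE\,\mu(Q_r,\xi)$. The minimum is attained, and it depends continuously on $a$ for locally uniform convergence. Every competitor satisfies $Du(\overline Q)=|Q|\xi$. It follows that $\mu(Q,\cdot)/|Q|$ and $\sigma_r$ are norms lying between $|\cdot|$ and $\Lambda|\cdot|$. Also, for every $w\in BV(Q)$ and every affine function $p$ with gradient $\xi$,
\begin{equation}\label{mu-trace}
\mu(Q,\xi)\le\A(w,Q)+\Lambda\int_{\partial Q}|w-p|.
\end{equation}

\begin{lemma}\label{lemma-sigma}
The limit $\bs(\xi)=\lim_{r\to\infty}\sigma_r(\xi)$ exists and is a norm, and $\bs\le\sigma_r$ for all $r>0$. If \eqref{iso} holds, then $\bs(\xi)=\bar c\,|\xi|$ for some $\bar c\in[1,\Lambda]$.
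\end{lemma}

\begin{proof}
Let $O\in SO(d)$ and $R>r$. Pack $Q_R$ with disjoint translates of $OQ_r$, leaving a set of measure at most $CrR^{d-1}$. Use a minimizer in each small cube and $p_\xi$ elsewhere. On a common face, the cost of the jump is at most the sum of the costs of the two jumps to $p_\xi$. By \eqref{stat},
$$
\sigma_R(\xi)\le r^{-d}\,\EE\,\mu(OQ_r,\xi)+C(r/R)|\xi|.
$$
The choice $O=I$ shows that $\lim_{r\to\infty}\sigma_r=\inf_r\sigma_r$. Under \eqref{iso} we have $\EE\,\mu(OQ_r,O\xi)=\EE\,\mu(Q_r,\xi)$. Hence $\bs(O\xi)\le\bs(\xi)$ for all $O$ and $\xi$, which gives the last assertion.
\end{proof}

Let $\K$ be the class of $u\in BV_{\rm loc}(\R^d)$ such that
$$
|Du|(B(x,\rho))\le K\rho^{d-1}\qquad\text{for all }x\in\R^d,\ \rho>0,
$$
where $K$ is fixed by the next lemma. This class is convex and invariant under translations. Let $\K_1=\{u\in\K:0\le u\le1\}$.

\begin{lemma}\label{lemma-class}
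If $K=K(d,\Lambda)$ is large enough, the following hold.
\begin{itemize}
\item[(a)] Let $|\xi|=1$, and let $T$ be the truncation at the levels $\pm\sqrt d\,r$. There is a minimizer $u$ for $\mu(Q_r,\xi)$ such that $|u|\le\sqrt d\,r$ in $Q_r$ and $\frac12+\frac{T(u)}{2\sqrt d\,r}\in\K_1$.
\item[(b)] If $E$ is a minimizer of \eqref{tau}, then $\one_E\in\K_1$.
\item[(c)] If $E$ is a minimizer in $B(x,4L)$, then $\one_{E\cap B(x,3L)}\in\K_1$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), the bound on $|u|$ is obtained by truncating any minimizer inside $Q_r$. Let $B$ be a ball of radius $\rho$. Replacing $u$ by $0$ in the convex set $B\cap Q_r$, whose boundary has area at most $C\rho^{d-1}$, gives $|Du|(B\cap\overline{Q_r})\le Cr\rho^{d-1}$. Outside $\overline{Q_r}$, the gradient of $T(u)$ is bounded by $1$ and is supported in a slab of width $Cr$. This contributes at most $Cr\rho^{d-1}$, and (a) follows.

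The same comparison proves (b). For (c), use \eqref{upper-density} in $B$ if $\rho\le L/4$, and in $B(x,3L)$ if $\rho>L/4$.
\end{proof}

\subsection{A concentration estimate}

We use Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Talagrand}. On a finite product of probability spaces, let
$$
d_T(\omega,S)=\sup_{c_i\ge0,\ \sum c_i^2\le1}\ \inf_{\omega'\in S}\ \sum_ic_i\one_{\{\omega_i\neq\omega_i'\}}.
$$
If $S$ and $S'$ are measurable and $d_T(\omega,S)\ge t$ for all $\omega\in S'$, then $\PP(S)\PP(S')\le e^{-t^2/4}$.

\begin{lemma}\label{lemma-conc}
Let $L>0$ and $0<\kappa<1$, and let $W\subset Q_{10L}$ be a Borel set. Let $\Phi:\K\to[0,\infty]$ be deterministic and not identically infinite, and put
$$
M=\inf_{u\in\K}\big\{\A(u,W)+\Phi(u)\big\}.
$$
Then
\begin{equation}\label{conc}
\PP\big(|M-\EE M|>C\kappa L^{d-1}\big)\le8\kappa^{-2}\exp\big(-\kappa^{d+1}L^{d-1}\big).
\end{equation}
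\end{lemma}

\begin{proof}
Since $|Du|(W)\le CL^{d-1}$ for $u\in\K$, the variable $M$ depends continuously on $a$ and takes values in $\inf\Phi+[0,CL^{d-1}]$.

Let $m=\lceil1/\kappa\rceil$. For $0\le j<m$, let $S_j$ be the set of points having at least one coordinate in $j+(0,1)+m\Z$. Each point lies in at most $d$ of these sets. Define $M_j$ in the same way as $M$, but with $a(x,\xi)$ replaced by $\Lambda|\xi|$ for $x\in S_j$. Every $u\in\K$ satisfies $|Du|(W\cap S_j)\le CL^{d-1}/m$ for some $j$. Therefore
\begin{equation}\label{corridor}
M\le\min_jM_j\le M+C\kappa L^{d-1}.
\end{equation}

The complement of $S_j$ consists of closed cubes of side $m-1$ at mutual distance at least $1$. By \eqref{dep}, $M_j$ is a function of independent variables $\omega_Q$, namely the restrictions of $a$ to those cubes $Q$ that meet $W$. Given $\omega$ and $\epsilon>0$, let $u$ be an $\epsilon$-minimizer for $M_j(\omega)$, and set $c_Q=\Lambda|Du|(W\cap Q)$. For every $\omega'$,
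$$
M_j(\omega')\le M_j(\omega)+\epsilon+\sum_Qc_Q\one_{\{\omega_Q\ne\omega'_Q\}},
\qquad\sum_Qc_Q^2\le V:=Cm^{d-1}L^{d-1}.
$$
Talagrand's inequality gives $\PP(M_j\le b)\,\PP(M_j\ge b+t)\le e^{-t^2/(4V)}$ for all $b$ and all $t>0$. Hence, if $b_j$ is a median of $M_j$,
$$
\PP(|M_j-b_j|\ge t)\le4e^{-t^2/(4V)}.
$$

Take $t=C\kappa L^{d-1}$ with $C$ large, and let $b=\min_jb_j$. By \eqref{corridor}, we have $|M-b|\le C\kappa L^{d-1}$ outside an event of probability at most
$$
q=8\kappa^{-1}\exp(-\kappa^{d+1}L^{d-1}).
$$
If $q>\kappa$, then \eqref{conc} is trivial. Otherwise $|\EE M-b|\le C(\kappa+q)L^{d-1}\le C\kappa L^{d-1}$, and \eqref{conc} follows.
\end{proof}

\subsection{Convergence rates: the lower bound}

From now on we fix $0<\beta<\frac{d-1}{4d+1}$. For $L\ge1$ we set
\begin{equation}\label{scales}
\kappa=L^{-\beta},\qquad\ell_1=\kappa L,\qquad\ell_2=\kappa^2L,\qquad\ell_3=\kappa^3L,\qquad s_0=d-1-3d\beta.
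\end{equation}
We write $U^+=U^{(3+\sqrt d)\ell_1}$. We assume that $L\ge L_0$, where $L_0=L_0(d,\beta)$ is so large that $\sqrt d\,\ell_2<\ell_1$ and $100\,d\,\ell_1\le L$.

Let $u^*=u*\varphi_{\ell_1}$, where $\varphi_{\ell_1}$ is a standard radial mollifier supported in $B_{\ell_1}$. For every Borel set $V$,
\begin{equation}\label{moll}
\ell_1^{-1}\|u^*-u\|_{L^1(V)}+\|\nabla u^*\|_{L^1(V)}+\ell_1\|\nabla^2u^*\|_{L^1(V)}\le C|Du|(V^{\ell_1}),
\end{equation}
and $\int_V\bs(\nabla u^*)\le\int_{V^{\ell_1}}\bs(Du)$ by Jensen's inequality.

The cost of staying close to a profile $g$ in a set $W$ is measured by
\begin{equation}\label{M}
M(g,W)=\inf_{w\in\K}\Big\{\A(w,W)+\frac{2d\Lambda}{\ell_2}\|w-g\|_{L^1(W)}\Big\}.
\end{equation}

\begin{lemma}\label{lemma-mean}
Let $g\in\K_1$ be deterministic. Let $U\subset Q_{8L}$ and $W$ be Borel sets with $U^{2\ell_1}\subset W\subset Q_{10L}$. Then
$$
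\int_U\sigma_{\ell_2}(\nabla g^*)\le\EE\,M(g,W)+C\kappa L^{d-1}.
$$
\end{lemma}

\begin{proof}
Let $V=U^{\ell_1}$. For $|z|\le\ell_1$ we have $V+z\subset W$. By \eqref{stat} and the translation invariance of $\K$,
$$
\EE\,M(g(\cdot+z),V)=\EE\,M(g,V+z)\le\EE\,M(g,W).
$$
The expression minimized in \eqref{M} is jointly convex in $(w,g)$, and $\K$ is convex. Hence $g\mapsto\EE\,M(g,V)$ is convex, and it is Lipschitz on $L^1(V)$. Averaging over $z$ with the weight $\varphi_{\ell_1}$, we obtain
\begin{equation}\label{Jensen}
\EE\,M(g^*,V)\le\EE\,M(g,W).
\end{equation}

Next let $w\in\K$ and $x\in U$. Let $p$ be the first-order Taylor polynomial of $g^*$ at $x$. By \eqref{mu-trace},
$$
\mu\big(Q_{\ell_2}(x),\nabla g^*(x)\big)\le\A\big(w,Q_{\ell_2}(x)\big)+\Lambda\int_{\partial Q_{\ell_2}(x)}|w-g^*|+\Lambda\int_{\partial Q_{\ell_2}(x)}|g^*-p|.
$$
We integrate over $x\in U$ and divide by $\ell_2^d$. All the closed cubes involved lie in $V$, and for almost every $x$ the trace of $w$ agrees with its restriction. By Fubini's theorem, the first two terms on the right contribute at most
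$$
\A(w,V)+\frac{2d\Lambda}{\ell_2}\|w-g^*\|_{L^1(V)}.
$$
For the third term we use $|(g^*-p)(x+y)|\le|y|^2\int_0^1|\nabla^2g^*(x+ty)|\,dt$. By \eqref{moll}, it contributes at most
$$
C\ell_2\|\nabla^2g^*\|_{L^1(V)}\le C(\ell_2/\ell_1)L^{d-1}=C\kappa L^{d-1}.
$$
Taking the infimum over $w$, we arrive at
$$
\ell_2^{-d}\int_U\mu\big(Q_{\ell_2}(x),\nabla g^*(x)\big)\,dx\le M(g^*,V)+C\kappa L^{d-1}.
$$
Now take expectations and use \eqref{stat} and \eqref{Jensen}.
\end{proof}

\begin{theorem}\label{theorem-lower}
With probability at least $1-C\exp(-L^{s_0})$, for every $u\in\K_1$ and every Borel set $U\subset Q_{8L}$,
\begin{equation}\label{lower}
\int_U\bs(\nabla u^*)\le\int_U\sigma_{\ell_2}(\nabla u^*)\le\A(u,U^+)+C\kappa L^{d-1}.
\end{equation}
\end{theorem}

\begin{proof}
The first inequality follows from Lemma \ref{lemma-sigma}.

Cover $Q_{10L}$ by $C\kappa^{-3d}$ disjoint cubes of side $\ell_3$. To each $u\in\K_1$ associate the list of its averages over these cubes, rounded down to multiples of $\kappa^3$. By the Poincar\'e inequality, two functions with the same list differ in $L^1(Q_{10L})$ by at most
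$$
C\ell_3L^{d-1}+C\kappa^3L^d=C\kappa^3L^d.
$$
Choose one function for each list that occurs. This gives a deterministic set $\mathcal N\subset\K_1$ with at most $\exp(C\kappa^{-3d}\log L)$ elements.

Fix also a partition of $\R^d$ into cubes of side $\ell_1$, and let $\mathcal W$ be the family of unions of such cubes that are contained in $Q_{10L}$. It has at most $\exp(C\kappa^{-d})$ elements. By Lemma \ref{lemma-conc},
\begin{equation}\label{net}
\EE\,M(g,W)\le M(g,W)+C\kappa L^{d-1}\qquad\text{for all }g\in\mathcal N,\ W\in\mathcal W,
\end{equation}
outside an event of probability at most
$$
C\exp\big(CL^{3d\beta}\log L-L^{d-1-(d+1)\beta}\big)\le C\exp(-L^{s_0}).
$$
Here we used $3d\beta<d-1-(d+1)\beta$, which is our assumption on $\beta$, and $s_0<d-1-(d+1)\beta$.

Suppose that \eqref{net} holds, and let $u$ and $U$ be given. Choose $g\in\mathcal N$ with the same list as $u$. Let $W\in\mathcal W$ be the union of the cubes that meet $U^{2\ell_1}$, so that $W\subset U^+$. Testing \eqref{M} with $w=u$ gives
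$$
M(g,W)\le\A(u,U^+)+C\kappa^3L^d/\ell_2=\A(u,U^+)+C\kappa L^{d-1}.
$$
Moreover,
$$
\|\nabla u^*-\nabla g^*\|_{L^1(U)}\le C\kappa^3L^d/\ell_1\le C\kappa L^{d-1}.
$$
These two bounds, Lemma \ref{lemma-mean} and \eqref{net} yield \eqref{lower}.
\end{proof}

The middle term in \eqref{lower} allows us to compare the cell problems at two different scales.

\begin{theorem}\label{theorem-cell}
For all $r\ge1$ and $\xi\in\R^d$,
\begin{equation}\label{cell-rate}
0\le\sigma_r(\xi)-\bs(\xi)\le Cr^{-\beta/(1-2\beta)}|\xi|.
\end{equation}
In particular, $\sigma_{\ell_2}(\xi)\le\bs(\xi)+C\kappa|\xi|$.
\end{theorem}

\begin{proof}
We may assume that $|\xi|=1$. Let $u$ be the minimizer for $\mu(Q_L,\xi)$ given by Lemma \ref{lemma-class}(a), and let $U=Q_{L+4\ell_1}$. The truncation $T$ does not change $u$ in $U^+$. We apply \eqref{lower} to $\frac12+\frac{T(u)}{2\sqrt d\,L}$ and multiply by $2\sqrt d\,L$.

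Since $u^*-p_\xi$ has compact support in $U$, the average of $\nabla u^*$ over $U$ is $\xi$. By Jensen's inequality, on the event of Theorem \ref{theorem-lower},
$$
L^d\sigma_{\ell_2}(\xi)\le\int_U\sigma_{\ell_2}(\nabla u^*)\le\A(u,U^+)+C\kappa L^d\le\mu(Q_L,\xi)+C\kappa L^d.
$$
The complementary event has probability at most $C\kappa$, and $\sigma_{\ell_2}(\xi)\le\Lambda$. Taking expectations gives $\sigma_{\ell_2}(\xi)\le\sigma_L(\xi)+C\kappa$.

Since $\ell_2=L^{1-2\beta}$, this says that for all large $r$,
$$
\sigma_r(\xi)\le\sigma_{r^{1/(1-2\beta)}}(\xi)+Cr^{-\beta/(1-2\beta)}.
$$
We sum this inequality along the sequence $r_k=r^{(1-2\beta)^{-k}}$, which grows faster than geometrically. This proves \eqref{cell-rate} for large $r$. For bounded $r$ the estimate is trivial.
\end{proof}

\subsection{Convergence rates: the upper bound}

\begin{theorem}\label{theorem-upper}
With probability at least $1-C\exp(-L^{s_0})$, the following holds. For every $u\in BV(\R^d)$ with $0\le u\le1$ there is $v\in BV(Q_{8L})$ with $0\le v\le1$ such that
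\begin{equation}\label{upper-L1}
\|v-u\|_{L^1(Q_{8L})}\le C\kappa L\,|Du|(\R^d),
\end{equation}
and, for every Borel set $U\subset Q_{8L}$,
\begin{equation}\label{upper}
\A(v,U)\le\int_{U^+}\bs(Du)+C\kappa\,|Du|(\R^d).
\end{equation}
Moreover, $v=u$ at almost every point $y\in Q_{8L}$ such that $u$ is constant in $B(y,2\ell_1)$.
\end{theorem}

\begin{proof}
Let $|\xi|=1$. By Lemma \ref{lemma-class}(a), the variable $\mu(Q_r,\xi)/(2\sqrt d\,r)$ has the form considered in Lemma \ref{lemma-conc}, with $L=r$ and $W=\overline{Q_r}$. Here $\Phi$ is $0$ on functions equal to $\frac12+\frac{T(p_\xi)}{2\sqrt d\,r}$ outside $Q_r$, and is $\infty$ otherwise. Taking $r=\ell_2$ and using Theorem \ref{theorem-cell}, we find that for each translate $Q$ of $Q_{\ell_2}$,
\begin{equation}\label{good-cubes}
\mu(Q,\xi)\le|Q|\big\{\bs(\xi)+C\kappa|\xi|\big\}
\end{equation}
outside an event of probability at most $8\kappa^{-2}\exp(-L^{d-1-(3d-1)\beta})$.

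Fix a grid of cubes of side $\ell_2$. We take a union bound over the grid cubes that meet $Q_{8L}$ and over $\xi$ in a $\kappa$-net of the unit sphere. The number of events is bounded by a power of $L$. Since $\mu(Q,\cdot)/|Q|$ and $\bs$ are homogeneous and $\Lambda$-Lipschitz, \eqref{good-cubes} holds for all these cubes and all $\xi\in\R^d$, with probability at least $1-C\exp(-L^{s_0})$. We work on this event.

For each of these cubes $Q$, let $p_Q$ be the affine function with the same average as $u^*$ on $Q$ and with gradient $\xi_Q=|Q|^{-1}\int_Q\nabla u^*$. By the Poincar\'e and trace inequalities and \eqref{moll},
\begin{equation}\label{affine}
\begin{aligned}
\sum_Q\Big\{\ell_2^{-1}\|u^*-p_Q\|_{L^1(Q)}+\|u^*-p_Q\|_{L^1(\partial Q)}\Big\}
&\le C\ell_2\|\nabla^2u^*\|_{L^1(\R^d)}\\
&\le C\kappa|Du|(\R^d).
\end{aligned}
\end{equation}
Let $v_Q$ minimize $\A(\cdot,\overline Q)$ among functions equal to $p_Q$ outside $Q$, and set $v=v_Q$ in $Q$. On a face shared by $Q$ and $Q'$, the jump of $v$ is
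$$
(v_Q-p_Q)+(p_Q-u^*)+(u^*-p_{Q'})+(p_{Q'}-v_{Q'}).
$$
The costs of the first and last terms are included in $\mu(Q,\xi_Q)$ and $\mu(Q',\xi_{Q'})$. Hence
$$
\A(v,U)\le\sum_{\overline Q\cap U\ne\emptyset}\Big\{\mu(Q,\xi_Q)+\Lambda\|u^*-p_Q\|_{L^1(\partial Q)}\Big\}.
$$
By \eqref{good-cubes} and Jensen's inequality,
$$
\mu(Q,\xi_Q)\le\int_Q\big\{\bs(\nabla u^*)+C\kappa|\nabla u^*|\big\}.
$$
Together with \eqref{affine}, this gives \eqref{upper}.

Since $v_Q-p_Q$ vanishes outside $Q$, we also have
$$
\|v_Q-p_Q\|_{L^1(Q)}\le C\ell_2|D(v_Q-p_Q)|(\overline Q)\le C\ell_2\int_Q|\nabla u^*|.
$$
With \eqref{affine} and \eqref{moll}, this proves \eqref{upper-L1}. If $y\in Q$ and $u$ is constant in $B(y,2\ell_1)$, then $u^*$, $p_Q$ and $v_Q$ all equal this constant in $Q$. Finally, truncating $v$ to $[0,1]$ preserves all three properties.
\end{proof}

For $L\ge L_0$, let $\G_L$ be the event on which both \eqref{net} and \eqref{good-cubes} hold as described above. For $L<L_0$, let $\G_L=\emptyset$. The conclusions of Theorems \ref{theorem-lower} and \ref{theorem-upper} hold on $\G_L$, and
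\begin{equation}\label{good}
\PP(\G_L)\ge1-C\exp(-L^{s_0})\qquad\text{for all }L\ge1.
\end{equation}

\section{An iteration scheme for the flatness of sets}

This section is deterministic. We adapt the iteration of \cite[Lemma 5.1]{ASm} and \cite[Theorem 3.2]{ASh} to sets, with the normal of an approximating half-space in the role of the slope.

\begin{lemma}\label{lemma-h}
Let $E$ be measurable, and let $\nu,\nu'$ be unit vectors.
\begin{itemize}
\item[(a)] If $B(x',r')\subset B(x,r)$, then
$$
r'h(E,x',r',\nu)\le r\,h(E,x,r,\nu)+|(x'-x)\cdot\nu|.
$$
\item[(b)] If $\delta=h(E,x,r,\nu)$ and $\delta'=h(E,x,r,\nu')$, then
$$
|\delta-\delta'|\le|\nu-\nu'|\le2\max\{\delta,\delta'\}.
$$
\item[(c)] If $y\in\partial E\cap B(x,r)$, then $|(y-x)\cdot\nu|\le r\,h(E,x,r,\nu)$.
\end{itemize}
\end{lemma}

\begin{proof}
Only the second inequality in (b) does not follow at once from \eqref{flat}. Suppose it fails, and let $y=x+t(\nu'-\nu)/|\nu'-\nu|$ with $t<r$ close to $r$. Then
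$$
(y-x)\cdot\nu'=\tfrac t2|\nu-\nu'|>\delta'r\qquad\text{and}\qquad(y-x)\cdot\nu=-\tfrac t2|\nu-\nu'|<-\delta r.
$$
So, up to null sets, a neighborhood of $y$ is contained both in $E$ and in its complement. This is impossible.
\end{proof}

\begin{theorem}\label{theorem-scheme}
Let $\vartheta<1$ be a power of $2$, let $\varepsilon_1,\alpha,C_1>0$, and let $X\ge(2C_1/\varepsilon_1)^{1/\alpha}$. Suppose that
\begin{equation}\label{step}
h(E,x,\vartheta r)\le\tfrac12h(E,x,r)+C_1r^{-\alpha}
\end{equation}
whenever $r\in[X,R]$ is a power of $2$ and $h(E,x,r)\le\varepsilon_1$. If $h(E,x,R,\nu)\le\varepsilon_1/2$, then \eqref{Lip} and \eqref{decay} hold for $X\le r\le R$, with $\gamma=\log2/\log(1/\vartheta)$ and with $C$ depending only on $\vartheta$, $\alpha$ and $C_1$.
\end{theorem}

\begin{proof}
Let $r_0$ be the power of $2$ in $(R/2,R]$, and let $r_j=\vartheta^jr_0$. If $r>r_0$, both estimates follow from Lemma \ref{lemma-h}(a). Otherwise choose $k\ge0$ with $r_{k+1}<r\le r_k$.

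Let $\nu_0=\nu$. For $j\ge1$, let $\nu_j$ attain the minimum in $h(E,x,r_j)$. Set $f_j=h(E,x,r_j,\nu_j)$. Then $f_0\le2h(E,x,R,\nu)\le\varepsilon_1$, and $C_1r_j^{-\alpha}\le\varepsilon_1/2$ for $j\le k$. By induction, $f_j\le\varepsilon_1$ and $f_{j+1}\le\frac12f_j+C_1r_j^{-\alpha}$ for $j\le k$. Consequently
\begin{equation}\label{fj}
f_j\le2^{-j}f_0+2C_1r_j^{-\alpha}\qquad\text{for }0\le j\le k.
\end{equation}
Since $h(E,x,r,\nu_k)\le f_k/\vartheta$ and $2^{-k}\le C(r/R)^\gamma$, this gives \eqref{decay}.

By Lemma \ref{lemma-h}(a) and (b), applied in $B(x,r_{j+1})$, we have $|\nu_{j+1}-\nu_j|\le2(f_{j+1}+f_j/\vartheta)$. The errors in \eqref{fj} are summable, so
$$
|\nu_k-\nu|\le C\sum_{j=0}^kf_j\le C\big\{f_0+r_k^{-\alpha}\big\}.
$$
Estimate \eqref{Lip} now follows from $h(E,x,r,\nu)\le f_k/\vartheta+|\nu_k-\nu|$.
\end{proof}

\section{Interior estimates and proof of Theorems \ref{main-1} and \ref{main-2}}

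In this section we assume \eqref{iso} as well, so that $\bs=\bar c\,|\cdot|$. Our task is to verify \eqref{step}.

A set $F$ is a \emph{$\lambda$-minimizer of perimeter} in $D$ if
$$
|D\one_F|(U)\le|D\one_G|(U)+\lambda|F\triangle G|
$$
whenever $U$ is open and $F\triangle G\Subset U\Subset D$. We use the following classical facts.

\begin{theorem}\label{theorem-classical}
There are positive constants $c$, $\varepsilon_*$, $C_*$, depending only on $d$, with the following properties. Let $F$ be a $\lambda$-minimizer of perimeter in $B(x,r)$, with $x\in\partial F$ and $\lambda r\le1$.
\begin{itemize}
\item[(a)] The density estimate \eqref{density} holds for $F$ and $0<\rho<r$.
\item[(b)] If $h(F,x,r)+\lambda r\le\varepsilon_*$, then for $0<\theta<1$,
$$
h(F,x,\theta r)\le C_*\theta^{1/4}\big\{h(F,x,r)+\sqrt{\lambda r}\big\}.
$$
\item[(c)] If $d\le7$, then for each $\varepsilon>0$ there is $\theta_*=\theta_*(d,\varepsilon)>0$ such that $h(F,x,\theta r)\le\varepsilon$ for $0<\theta\le\theta_*$.
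\end{itemize}
\end{theorem}

We indicate how these statements are contained in \cite{Maggi}. Part (a) is Theorem 21.11 there.

For (b), small flatness implies small excess in a smaller cylinder, by compactness (Chapters 21 and 22). The reverse Poincar\'e inequality (Theorem 24.1) then bounds the excess by $C\{h(F,x,r)^2+\lambda r\}$. By the regularity theorem (Theorem 26.3), $F$ coincides in $B(x,cr)$ with the subgraph of a function whose gradient has $C^{1/4}$ seminorm at most $Cr^{-1/4}\{h(F,x,r)+\sqrt{\lambda r}\}$. This gives (b) for $\theta\le c$, and the remaining range is trivial.

If (c) failed, rescaled counterexamples would converge in $L^1_{\rm loc}$ to an entire perimeter minimizer with the origin on its boundary. For $d\le7$ such a set is a half-space (Chapter 28, after \cite{Simons}). By (a), the flatness of the rescaled sets would then tend to zero, a contradiction.

\begin{lemma}\label{lemma-approx}
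Suppose that $\G_L$ occurs. Let $|x|\le L$, let $E$ be a minimizer in $B(x,4L)$, and let $\lambda=\sqrt\kappa/L$. Then there is a $\lambda$-minimizer of perimeter $F$ in $B(x,L)$ such that
\begin{equation}\label{approx}
|(E\triangle F)\cap B(x,L)|\le C\sqrt\kappa\,L^d.
\end{equation}
\end{lemma}

\begin{proof}
Let $u=\one_{E\cap B(x,3L)}$. By Lemma \ref{lemma-class}(c), $u\in\K_1$, and in particular $|Du|(\R^d)\le CL^{d-1}$. Define
$$
\psi=\frac1L\int_L^{2L}\one_{B(x,\rho)}\,d\rho,\qquad I=\frac1L\int_L^{2L}\A(E,B(x,\rho))\,d\rho.
$$
The function $\psi$ is continuous and equals $1$ in $B(x,L)$. Also,
$$
\frac1L\int_L^{2L}\one_{B(x,\rho)^+}\,d\rho\le\psi+C\kappa.
$$
We apply \eqref{lower} with $U=B(x,\rho)$ and average over $\rho\in(L,2L)$. This gives
\begin{equation}\label{I-lower}
\bar c\int\psi\,|\nabla u^*|\le I+C\kappa L^{d-1}.
\end{equation}

Next let $G\subset B(x,4L)$ be any set of finite perimeter, and let $v$ be the function that Theorem \ref{theorem-upper} associates with $\one_G$. By \eqref{paste} and \eqref{upper}, for almost every $\rho\in(L,2L)$,
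$$
\A(E,B(x,\rho))\le\bar c\,|D\one_G|\big(B(x,\rho)^+\big)+C\kappa|D\one_G|(\R^d)+\Lambda\int_{\partial B(x,\rho)}|v-u|.
$$
Averaging over $\rho$ and using \eqref{upper-L1}, we find a constant $C_2$ such that
\begin{equation}\label{I-upper}
I\le J(G):=\int(\bar c\,\psi+C_2\kappa)\,d|D\one_G|+\frac\Lambda L\int_{B(x,2L)\setminus B(x,L)}|\one_G-u|.
\end{equation}

Let $F$ minimize
$$
J_\lambda(G)=J(G)+\lambda\int_{B(x,L)}|\one_G-u|
$$
among subsets of $B(x,4L)$ of finite perimeter. Such a set exists by compactness and lower semicontinuity. In $B(x,L)$ the weight $\bar c\,\psi+C_2\kappa$ is a constant not less than $1$. Hence $F$ is a $\lambda$-minimizer of perimeter there.

The sets $G_t=\{u^*>t\}$ are admissible for almost every $t\in(0,1)$, and $\int_0^1|\one_{G_t}-u|\,dt=|u^*-u|$. By the coarea formula, \eqref{moll} and \eqref{I-lower},
$$
J_\lambda(F)\le\int_0^1J_\lambda(G_t)\,dt\le\int(\bar c\,\psi+C_2\kappa)|\nabla u^*|+\frac CL\|u^*-u\|_{L^1(\R^d)}\le I+C\kappa L^{d-1}.
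$$
Since $J(F)\ge I$ by \eqref{I-upper}, we conclude that $\lambda\int_{B(x,L)}|\one_F-u|\le C\kappa L^{d-1}$. This is \eqref{approx}.
\end{proof}

\begin{lemma}\label{lemma-transfer}
There is a constant $C_3$ with the following property. Let $E$ and $F$ be as in Lemma \ref{lemma-approx}, with $x\in\partial E$. Set $\eta=C_3\kappa^{1/(2d)}$, and suppose that $2\eta\le\theta\le1/16$. Then there is $x'\in\partial F$ with $|x'-x|\le\eta L$ such that
\begin{align}
h(F,x',L/4)&\le16\,h(E,x,4L)+8\eta,\label{transfer-1}\\
h(E,x,\theta L)&\le2\,h(F,x',2\theta L)+2\eta/\theta.\label{transfer-2}
\end{align}
\end{lemma}

\begin{proof}
Let $y\in B(x,L/2)$. We claim that if one of the sets $E,F$ has full measure in $B(y,\eta L)$, then the other has full measure in $B(y,\eta L/2)$. The same holds for the complements.

Indeed, suppose that $E$ has full measure in $B(y,\eta L)$ and $F$ does not have full measure in $B(y,\eta L/2)$. Then either $F$ is null in the smaller ball, or that ball contains a point of $\partial F$. By Theorem \ref{theorem-classical}(a), in both cases $|B(y,\eta L)\setminus F|\ge c(\eta L)^d$. This contradicts \eqref{approx} if $C_3$ is large. The other cases are identical, with \eqref{density} used for $E$.

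Since $x\in\partial E$, the claim with $y=x$ shows that $B(x,\eta L)$ contains a point $x'\in\partial F$. The claim also shows that for every ball $B(y,\rho)\subset B(x,L/2)$ and every $\nu$,
$$
\rho\,h(F,y,\rho,\nu)\le(\rho+\eta L)\,h(E,y,\rho+\eta L,\nu)+\eta L,
$$
and that the same holds with $E$ and $F$ interchanged.

Taking $B(y,\rho)=B(x',L/4)$ and using Lemma \ref{lemma-h}(a), we get \eqref{transfer-1}. For \eqref{transfer-2}, use the interchanged inequality in $B(x,\theta L)$. Then apply Lemma \ref{lemma-h}(a) to the inclusion $B(x,\theta L+\eta L)\subset B(x',2\theta L)$.
\end{proof}

We can now prove the main theorems.

\begin{proof}[\bf Proof of Theorem \ref{main-1}]
Choose $\beta\in(0,\frac{d-1}{4d+1})$ so small that $s_0>s$, and let $\alpha=\beta/(2d)$. For $z\in\Z^d$, let
$$
Y_z=\sup\Big(\{1\}\cup\big\{L\in\{2,4,8,\dots\}:\ a(\cdot+z,\cdot)\notin\G_L\big\}\Big).
$$
Set $\X(x)=C_4Y_z$ for $x\in z+[0,1)^d$, where $C_4\ge4\sqrt d$ is a large constant fixed below. Summing the failure probabilities in \eqref{good} over dyadic $L$, and using $s_0>s$, we obtain \eqref{tail}.

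Fix a power of $2$, denoted $\theta$, such that $\theta\le1/16$ and $32C_*(8\theta)^{1/4}\le1/2$. Let $\varepsilon_1=\varepsilon_*/32$.

Let $r\in[\X(x),R]$ be a power of $2$ with $h(E,x,r)\le\varepsilon_1$, and put $L=r/4$. Then $L>Y_z$ and $|x-z|\le L$. After a translation by $z$, Lemmas \ref{lemma-approx} and \ref{lemma-transfer} apply, provided that $C_4$ is so large that $2\eta\le\theta$. By \eqref{transfer-1},
$$
h(F,x',L/4)+\lambda L/4\le\varepsilon_*/2+8\eta+\sqrt\kappa\le\varepsilon_*,
$$
again if $C_4$ is large. Theorem \ref{theorem-classical}(b) in $B(x',L/4)$, together with \eqref{transfer-1} and \eqref{transfer-2}, gives
$$
\begin{aligned}
h(E,x,\theta r/4)&\le2C_*(8\theta)^{1/4}\big\{16\,h(E,x,r)+8\eta+\kappa^{1/4}\big\}+2\eta/\theta\\
&\le\tfrac12h(E,x,r)+C_1r^{-\alpha}.
\end{aligned}
$$
Here we used $\kappa^{1/4}\le\kappa^{1/(2d)}=L^{-\alpha}$. The constant $C_1$ does not depend on $C_4$, so we may also require $C_4\ge(2C_1/\varepsilon_1)^{1/\alpha}$. Theorem \ref{theorem-scheme}, with $\vartheta=\theta/4$ and $X=\X(x)$, completes the proof with $\varepsilon_0=\varepsilon_1/2$.
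\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-2}]
Fix $\theta_0\le1/16$ with $8\theta_0\le\theta_*(d,\varepsilon_0/4)$. Let $4L$ be the power of $2$ in $(R/2,R]$. If $r>\theta_0L$, then \eqref{decay-7} is trivial, because $h\le1$.

Otherwise $L\ge\X(x)$. After increasing $C_4$, Lemmas \ref{lemma-approx} and \ref{lemma-transfer} apply with $\theta=\theta_0$, and $2\eta/\theta_0\le\varepsilon_0/2$. By Theorem \ref{theorem-classical}(c) and \eqref{transfer-2},
$$
h(E,x,\theta_0L)\le\varepsilon_0/2+2\eta/\theta_0\le\varepsilon_0.
$$
Estimate \eqref{decay}, applied in $B(x,\theta_0L)$, now gives \eqref{decay-7}.

Almost surely, $\X$ is finite everywhere. Let $E$ be a minimizer in $\R^d$ and let $x\in\partial E$. Letting $R\to\infty$ in \eqref{decay-7}, we obtain $h(E,x,r)\le Cr^{-\alpha}$ for all $r\ge\X(x)$.

Let $\nu_j$ attain the minimum in $h(E,x,2^j)$. By Lemma \ref{lemma-h}, $|\nu_{j+1}-\nu_j|\le C2^{-j\alpha}$ whenever $2^j\ge\X(x)$. Hence $\nu_j$ converges to a unit vector $\nu$, with $|\nu_j-\nu|\le C2^{-j\alpha}$. This yields \eqref{Bernstein} at the point $x$. By Lemma \ref{lemma-h}(a) and (b), the limit $\nu$ is the same for all $x\in\partial E$.
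\end{proof}

\section{Planar boundary data and proof of Theorems \ref{main-rate} and \ref{main-graph}}

In this last section we apply the preceding results to problem \eqref{tau}.

\begin{proof}[\bf Proof of Theorem \ref{main-rate}]
By \eqref{good}, we may assume that $\G_L$ occurs. Write $P=P_\nu$.

We begin with the upper bound in \eqref{rate}. Apply Theorem \ref{theorem-upper} to $\one_{P\cap B_{3L}}$, and let $w=v$ in $B_L$ and $w=\one_P$ outside $B_L$. In $B_{2L}$, the function $v$ equals $\one_P$ outside the slab $\{|x\cdot\nu|\le2\ell_1\}$. So the jump of $w$ across $\partial B_L$ costs at most $C\ell_1L^{d-2}=C\kappa L^{d-1}$. By the coarea formula and \eqref{upper},
\begin{equation}\label{tau-upper}
\tau(L,\nu)\le\A(w,\overline{B_L})\le\bs(\nu)\,\omega_{d-1}L^{d-1}+C\kappa L^{d-1}.
\end{equation}

For the lower bound, let $E$ be a minimizer of \eqref{tau}. Set $u=\one_E$, which belongs to $\K_1$ by Lemma \ref{lemma-class}(b), and let $U=B_{L+2\ell_1}$. The function $u^*-\one_P^*$ has compact support in $U$. Therefore
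\begin{equation}\label{flux}
\int_U\nabla u^*=\int_U\nabla\one_P^*=-m\nu,\qquad\text{where }m=\int_U|\nabla\one_P^*|\ge\omega_{d-1}L^{d-1}.
\end{equation}
By Jensen's inequality and \eqref{lower},
\begin{equation}\label{tau-lower}
\bs(\nu)\,m\le\int_U\bs(\nabla u^*)\le\A(E,U^+)+C\kappa L^{d-1}\le\tau(L,\nu)+C\kappa L^{d-1}.
\end{equation}
This and \eqref{tau-upper} prove \eqref{rate}.

Suppose now that $\nu$ minimizes $\bs$ on the unit sphere, so that $\bs(\xi)\ge\bs(\nu)|\xi|$ for all $\xi$. By Lemma \ref{lemma-sigma}, every $\nu$ has this property under \eqref{iso}. From \eqref{tau-upper}--\eqref{tau-lower} we get
$$
\int_U\big\{|\nabla u^*|+\nu\cdot\nabla u^*\big\}\le C\kappa L^{d-1}.
$$
Let $e$ be a unit vector orthogonal to $\nu$. Then $|e\cdot\xi|^2\le2|\xi|\,(|\xi|+\nu\cdot\xi)$ for all $\xi$. The Cauchy--Schwarz inequality gives
$$
\|\partial_eu^*\|_{L^1(U)}\le C\sqrt\kappa\,L^{d-1}.
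$$
Since $\partial_e\one_P^*=0$, integration along lines parallel to $e$ yields $\|u^*-\one_P^*\|_{L^1}\le C\sqrt\kappa\,L^d$. In view of \eqref{moll},
\begin{equation}\label{L1-plane}
|E\triangle P|\le C\sqrt\kappa\,L^d.
\end{equation}

Finally, let $x$ be a point with $t=x\cdot\nu>0$ such that $E$ has positive measure in every neighborhood of $x$. For $\rho<t$, the ball $B(x,\rho)$ does not meet $P$, so $E\setminus B(x,\rho)$ is admissible in \eqref{tau}. The argument for \eqref{density} then gives
$$
ct^d\le|E\cap B(x,t)|\le|E\triangle P|.
$$
By \eqref{L1-plane}, $t\le C\kappa^{1/(2d)}L$. The same reasoning applies to the complement of $E$ inside $P$, and \eqref{wander} follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-graph}]
We may assume that $L$ is large, and in particular that $t\le L/2$. Let $\beta$ be as in the proof of Theorem \ref{main-1}, so that $\alpha=\beta/(2d)$. By \eqref{tail} and a union bound over unit cubes, $\sup_{B_L}\X\le t$ with probability at least $1-CL^de^{-t^s}=1-CL^{-N}$. We work on the intersection of this event with $\G_L$.

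Let $x\in\partial E\cap B_{L/4}$. By \eqref{wander} and Lemma \ref{lemma-h}(a) and (c),
$$
h(E,x,L/2,\nu)\le CL^{-\alpha}\le\varepsilon_0.
$$
It follows from \eqref{Lip} that $h(E,x,r,\nu)\le Cr^{-\alpha}$ for $t\le r\le L/2$. Given $y\in\partial E\cap B_{L/4}$, we take $r=\min\{|x-y|+t,\,L/2\}$ and apply Lemma \ref{lemma-h}(c). This proves \eqref{rough}.

Let $x'$ denote the orthogonal projection of $x$ on $\nu^\perp$. Set $\delta=Ct^{-\alpha}$, with $C$ as in \eqref{rough}, so that $\delta\le1/2$ for large $L$. Then \eqref{rough} implies
$$
|(x-y)\cdot\nu|\le2\delta\big(|x'-y'|+t\big)\qquad\text{for all }x,y\in\partial E\cap B_{L/4}.
$$
For $z\in\nu^\perp$, define
$$
\phi(z)=\inf\big\{y\cdot\nu+2\delta|z-y'|:\ y\in\partial E\cap B_{L/4}\big\}.
$$
The function $\phi$ is $2\delta$-Lipschitz, and $0\le x\cdot\nu-\phi(x')\le2\delta t\le t$ for every $x\in\partial E\cap B_{L/4}$. This proves the last assertion.
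\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexander} K. S. Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. 25 (1997), 30--55.

\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{ASh} S. N. Armstrong and Z. Shen, \emph{Lipschitz estimates in almost-periodic homogenization}, Comm. Pure Appl. Math. 69 (2016), 1882--1923.

\bibitem{ASm} S. N. Armstrong and C. K. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 423--481.

\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987), 803--847.

\bibitem{BR} A. Bach and M. Ruf, \emph{Fluctuation estimates for the multi-cell formula in stochastic homogenization of partitions}, Calc. Var. Partial Differential Equations 61 (2022).

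\bibitem{BGP} M. Bassan, S. Gilboa, and R. Peled, \emph{Non-constant ground configurations in the disordered ferromagnet}, arXiv:2309.06437.

\bibitem{CL} L. A. Caffarelli and R. de la Llave, \emph{Planelike minimizers in periodic media}, Comm. Pure Appl. Math. 54 (2001), 1403--1441.

\bibitem{CDSZ} F. Cagnetti, G. Dal Maso, L. Scardia, and C. I. Zeppieri, \emph{Stochastic homogenisation of free-discontinuity problems}, Arch. Ration. Mech. Anal. 233 (2019), 935--974.

\bibitem{CGN} A. Chambolle, M. Goldman, and M. Novaga, \emph{Plane-like minimizers and differentiability of the stable norm}, J. Geom. Anal. 24 (2014), 1447--1489.

\bibitem{CT} A. Chambolle and G. Thouroude, \emph{Homogenization of interfacial energies and construction of plane-like minimizers in periodic media through a cell problem}, Netw. Heterog. Media 4 (2009), 127--152.

\bibitem{CiLe} M. Cicalese and G. P. Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. 206 (2012), 617--643.

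\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas, and R. Peled, \emph{Minimal surfaces in random environment}, arXiv:2401.06768.

\bibitem{DG} B. Dembin and C. Garban, \emph{Superconcentration for minimal surfaces in first passage percolation and disordered Ising ferromagnets}, Probab. Theory Related Fields (2024).

\bibitem{Feldman} W. M. Feldman, \emph{Quantitative homogenization of principal Dirichlet eigenvalue shape optimizers}, Comm. Pure Appl. Math. (2024).

\bibitem{HN} C. D. Howard and C. M. Newman, \emph{Geodesics and spanning trees for Euclidean first-passage percolation}, Ann. Probab. 29 (2001), 577--623.

\bibitem{Kesten} H. Kesten, \emph{Surfaces with minimal random weights and maximal flows: a higher dimensional version of first-passage percolation}, Illinois J. Math. 31 (1987), 99--166.

\bibitem{Maggi} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

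\bibitem{Newman} C. M. Newman, \emph{A surface view of first-passage percolation}, Proceedings of the International Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, 1995, 1017--1023.

\bibitem{NP} C. M. Newman and M. S. T. Piza, \emph{Divergence of shape fluctuations in two dimensions}, Ann. Probab. 23 (1995), 977--1005.

\bibitem{RT} R. Rossignol and M. Th\'eret, \emph{Lower large deviations and laws of large numbers for maximal flows through a box in first passage percolation}, Ann. Inst. Henri Poincar\'e Probab. Stat. 46 (2010), 1093--1131.

\bibitem{Simons} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.

\bibitem{Talagrand} M. Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. 81 (1995), 73--205.

\bibitem{Zhang} Y. Zhang, \emph{Limit theorems for maximum flows on a lattice}, Probab. Theory Related Fields 171 (2018), 149--202.

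\end{thebibliography}

\end{document}
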